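# Nonnegative vorticity in the plane: Lagrangian structure and nonlinear Markov processes down to $L^1$, and superposition for measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every weak solution of the planar Euler equations with nonnegative integrable vorticity is Lagrangian. We use this to extend the nonlinear Markov process of Rehmeier and Romito from $L^1\cap L^p$, $p\ge2$, to all probability densities. For arbitrary probability measures we construct a semiflow of weak solutions with no defect measure, and we represent every limit of smooth solutions by $\frac12$-Hölder paths. The last result rests on a universal bound for the displacement of fluid particles.

## 1. Introduction

Consider
$$\partial_t\omega+\operatorname{div}(u\omega)=0,\qquad u_t=K*\omega_t,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2},$$
on $\mathbb R^2$ with $\omega\ge0$. Rescaling time, we normalize the total mass to be $1$. Let $\mathcal P$ be the space of probability measures with the weak topology, and let $\mathcal P^{ac}=\mathcal P\cap L^1$. Let $\Omega=C([0,\infty);\mathbb R^2)$, with paths $\gamma$ and natural filtration $(\mathcal F_s)$.

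A **weak solution** is a curve $\omega\in C([0,\infty);\mathcal P)$ such that, for all $\varphi\in C_c^\infty$ and $t\ge0$,
$$\int\varphi\,d\omega_t-\int\varphi\,d\omega_0=\int_0^t\!\iint_{y\ne z}H_\varphi(y,z)\,d\omega_s(y)\,d\omega_s(z)\,ds,\tag{1}$$
where
$$H_\varphi(y,z)=\tfrac12K(y-z)\cdot\big(\nabla\varphi(y)-\nabla\varphi(z)\big).$$
This is the symmetrized formulation of Delort and Schochet [D, S]. Since $|H_\varphi|\le\|D^2\varphi\|_\infty$, it extends to smooth $\varphi\in C_b^2$. For vorticity bounded in $L^p$ with $p\ge4/3$, it is the distributional formulation used in [RR]. Below $4/3$ the product $u\omega$ need not be locally integrable.

Let $E\subset\mathcal P$. A **solution flow** on $E$ is a family of $E$-valued weak solutions $(\omega^\zeta)_{\zeta\in E}$ with $\omega^\zeta_0=\zeta$ and $\omega^\zeta_{s+t}=\omega_t^{\omega^\zeta_s}$ for all $s,t\ge0$. A **nonlinear Markov process** on $E$, in the sense of [RRö], is a family of laws $(\mathbb P_\zeta)_{\zeta\in E}$ on $\Omega$ with marginals $\omega_t^\zeta\in E$ and $\omega_0^\zeta=\zeta$, such that for all $s,t\geq 0$ and Borel $B$,
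$$\mathbb P_\zeta(\gamma_{s+t}\in B\mid\mathcal F_s)=\mathbb P_{\omega^\zeta_s}(\gamma_t\in B\mid\gamma_0=y)\big|_{y=\gamma_s}\qquad\mathbb P_\zeta\text{-a.s.}\tag{2}$$

We use the following theorem of Bouchut and Crippa [BC]; see also [BBC]. Put $K_\delta(z)=z^\perp/(2\pi\max(\delta,|z|)^2)$.

**Flow theorem.** *Let $\omega\in L^\infty((0,\infty);L^1)$ and $u=K*\omega$. There is a map $X:\mathbb R^2\to\Omega$, unique up to null sets, such that $t\mapsto X_t(x)$ is an absolutely continuous integral curve of $u$ starting at $x$ for a.e. $x$, and each $X_t$ preserves Lebesgue measure. Each $X_t$ is invertible a.e., and $X_{s+t}=\tilde X_t\circ X_s$ a.e., where $\tilde X$ is the flow of $u_{s+\cdot}$. The flows $X^\delta$ of the Lipschitz divergence-free fields $K_\delta*\omega$ satisfy $X^\delta_t\to X_t$ locally in measure as $\delta\to0$.*

A solution is **Lagrangian** if $\omega_t=(X_t)_\#\omega_0$ for every $t$, that is, $\omega_t\circ X_t=\omega_0$ a.e.

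### Known results

Rehmeier and Romito [RR] prove two theorems.

1. A nonnegative solution with $|u|/(1+|x|)\in L^1(d\omega_t\,dt)$ on bounded time intervals is a superposition of integral curves of $u$.
2. For $p\ge2$ there is a solution flow on $\mathcal P\cap L^p$, and it determines a unique nonlinear Markov process carried by integral curves.

They leave open whether weak solutions of low integrability are Lagrangian, and whether the Markov process exists for $p<2$.

Every weak solution bounded in $L^p$ is Lagrangian if $p\ge2$ [DL, LMN]. For nonnegative solutions, the linear theory of Brué, Colombo and De Lellis [BCD] reaches $p>3/2$. For smaller $p$, the results I know concern solutions obtained by particular approximations [BBC, CS, CNSS]. On the torus, Brué, Colombo and Kumar [BCK] construct sign-changing weak solutions in $L^p$, for some $p>1$, that are not renormalized, and they ask for the critical exponent. Recent preprints [Co] prove nonuniqueness for a nonnegative datum lying in every $L^p$ with $p<\infty$, so a selection is really needed.

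For measure data, Delort's existence theorem [D] assumes locally finite energy. Poupaud [P] treats all nonnegative measures, but adds a defect measure to the equation. Cao, Fan and Wang [CFW] bound the growth of the support of nonnegative $L^1$ solutions. Donati and Godard-Cadillac [DG] prove $\frac12$-Hölder bounds for point vortices, with constants depending on their number and intensities.

### New results

**Theorem 1.** *Let $\omega$ be a weak solution with $\omega_t\in L^1$ for a.e. $t$. Then $\omega_t\in L^1$ for every $t\ge0$, and $\omega$ is Lagrangian.*

Thus for nonnegative vorticity there is no critical exponent. Every integrable solution is renormalized and conserves its distribution function. It is a superposition solution with one trajectory through almost every initial point, and no integrability of $u\omega$ is needed.

**Theorem 2.** *There are a solution flow $(\omega^\zeta)$ on all of $\mathcal P^{ac}$ and a nonlinear Markov process $(\mathbb P_\zeta)$ on $\mathcal P^{ac}$ with these marginals, such that:*

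*(a) $\mathbb P_\zeta$ is concentrated on absolutely continuous integral curves of $K*\omega^\zeta$.*

*(b) For each $t$, $\omega^\zeta_t(\gamma_t)=\zeta(\gamma_0)$ almost surely, and $\omega_t^\zeta$ is equimeasurable with $\zeta$. In particular, the same process restricts to $\mathcal P\cap L^p$ for every $p\in[1,\infty]$.*

*(c) $\mathbb P_\zeta$ is the only law with marginals $(\omega^\zeta_t)$ satisfying (a) and (b). If $\zeta\in L^p$ with $p>3/2$, it is the only law with these marginals satisfying (a).*

Call a solution **classical** if its datum lies in $\mathcal P\cap C_c^\infty$ and it is the global smooth solution with that datum.

**Theorem 3.**

*(a) Every trajectory of every classical solution satisfies*
$$|\gamma_t-\gamma_s|^2\le2|t-s|\qquad\text{for all }s,t\geq 0.\tag{3}$$

*(b) Let $\zeta\in\mathcal P$ be arbitrary, and take classical solutions with data $\zeta_n\to\zeta$ and flows $X^n$. A subsequence of the path laws $X^n_\#\zeta_n$ converges. The marginals of any limit form a weak solution with datum $\zeta$. The limit is concentrated on locally uniform limits of fluid trajectories, and these satisfy (3).*

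*(c) There is a solution flow on all of $\mathcal P$.*

Part (b) gives continuous particle paths for Delort's vortex-sheet solutions obtained in this way, for which the integrability hypothesis of [RR] is not known. It also allows atoms and infinite energy. The exponent in (3) is optimal: a particle at distance $r$ from the centre of a small radial vortex is displaced by $2r$ in time $2\pi^2r^2$.

For singular measures I do not claim the Markov property, nor that the paths in (b) solve the ODE, whose right side need not be defined on the support of $\omega_t$. The flow in (c) is selected separately from that of Theorem 2.

## 2. Proof of Theorem 1

We test (1) with the logarithm of a weighted, smoothed cloud of fluid particles. Logarithmic estimates for flows go back to Crippa and De Lellis [CD]. The use of equi-integrability to gain $o(\log\frac1\delta)$ comes from [BC], and weights evolving along the flow appear in Bresch and Jabin [BJ]. The new ingredient is Lemma 5, which uses both the sign of $\omega$ and the symmetry of (1).

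### 2.1. Maximal functions

Let $0<\delta<\frac12$ and $L=\log(1/\delta)$. Put $\langle z\rangle=(\delta^2+|z|^2)^{1/2}$, a $1$-Lipschitz function. Constants $C$ are absolute. For $f\in L^1$ set
$$Mf(x)=\sup_{r\ge\delta}\frac1{r^2}\int_{B_r(x)}|f|,\qquad If(x)=\int\frac{|f(z)|}{\langle x-z\rangle^2}\,dz,$$
$$Gf(x)=Mf(x)+\sup_{r\ge\delta}\Big|\int_{|z-x|>r}\nabla K(x-z)f(z)\,dz\Big|.$$
Then $Gf\le C\,If\le C\delta^{-2}\|f\|_1$. Summing over dyadic annuli gives, for $R\ge\delta$,
$$\int_{B_R(x)}\frac{|f(z)|}{\langle x-z\rangle}dz\le CR\,Mf(x),\qquad\int_{|z-x|>R}\frac{|f(z)|}{|x-z|^3}dz\le\frac CRMf(x).\tag{4}$$

**Lemma 4.** *(i) If $R\ge\max(\delta,2|x-y|)$, then*
$$\Big|\int_{|z-x|>R}K(y-z)f(z)\,dz-K_\delta*f(x)\Big|\le CR\,Gf(x).$$

*(ii) For $w\ge0$, $\ \int w\,If\le CL(\|w\|_1+\|w\|_\infty)\|f\|_1$.*

*(iii) If $\omega\in L^1((0,T)\times\mathbb R^2)$, then $\int_0^T\!\int w_t\,G\omega_t\,dx\,dt=o(L)$ as $\delta\to0$, uniformly for $w\geq0$ in bounded subsets of $L^\infty_t(L^1\cap L^\infty)$.*

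*Proof.* (i) For $|z-x|>R$ we have $K_\delta(x-z)=K(x-z)$ and
$$|K(y-z)-K(x-z)-\nabla K(x-z)(y-x)|\le CR^2|x-z|^{-3}.$$
For $|z-x|\le R$ use $|K_\delta|\le C\langle\cdot\rangle^{-1}$. Now apply (4).

(ii) The kernel $\langle z\rangle^{-2}$ has integral at most $CL$ over $B_1$, and is at most $1$ outside $B_1$.

(iii) Write $\omega=\omega'+\omega''$ with $\|\omega'\|_{L^1_{t,x}}\le\varepsilon$ and $\omega''\in C_c^\infty$. By (ii), $\omega'$ contributes $O(\varepsilon L)$. Since $\nabla K$ has mean zero on circles centred at $0$, $G\omega''_t$ is bounded uniformly in $t$ and $\delta$. As $G$ is sublinear and $\varepsilon$ is arbitrary, the claim follows. ∎

### 2.2. The key estimate

Let $k(z)=\langle z\rangle^{-3}$. Then
$$|\nabla k|\le3\langle\cdot\rangle^{-4},\qquad|D^2k|\le C\langle\cdot\rangle^{-5},\qquad\int k=2\pi/\delta.$$

**Lemma 5.** *Let $f\in\mathcal P^{ac}$, let $\nu$ be a finite nonnegative measure, and let $N>0$. Put*
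$$\Psi=\log(1+k*\nu),\qquad b=\frac1{1+k*\nu},\qquad g=Gf+I(f1_{\{f>N\}}),$$
$$\Pi(dx,dy)=b(y)k(y-x)f(y)\,\nu(dx)\,dy.$$
*There is an absolute constant $C_0$ such that*
$$\Big|\iint H_\Psi(y,z)f(y)f(z)\,dy\,dz-\int\frac{\nabla k}{k}(y-x)\cdot(K_\delta*f)(x)\,d\Pi\Big|\le C_0\int g(x)\,d\Pi+C_0\int\min(f,N)\,Gf.$$

*Proof.* Note that **the second marginal of $\Pi$ is at most $f$**.

We have $\nabla\Psi=\int W_x\,\nu(dx)$, where $W_x(y)=b(y)\nabla k(y-x)$. The fields $W_x$ are Lipschitz uniformly in $x$. By Fubini's theorem, the first integral in the statement equals
$$\int\nu(dx)\iint\tfrac12K(y-z)\cdot\big(W_x(y)-W_x(z)\big)f(y)f(z)\,dy\,dz.$$
Write $\rho=\langle y-x\rangle$. We split the inner integral using the symmetric set
$$\mathcal N_x=\Big\{(y,z):\ \tfrac12\le\frac{\langle z-x\rangle}{\langle y-x\rangle}\le2\Big\}.$$

*Step 1: the complement of $\mathcal N_x$.* Here $|y-z|\ge\rho/2\ge\delta/2$, so we may undo the symmetrization. The inner integral becomes $\int W_x(y)\cdot V_x(y)f(y)\,dy$, where
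$$V_x(y)=\int_{\langle z-x\rangle>2\rho}K(y-z)f(z)\,dz+\int_{\langle z-x\rangle<\rho/2}K(y-z)f(z)\,dz.$$
The second term has size at most $C\rho\,Mf(x)$. Apply Lemma 4(i) to the first with $R^2=4\rho^2-\delta^2$. This gives
$$|V_x(y)-K_\delta*f(x)|\le C\rho\,Gf(x).$$
Also $|W_x(y)|\le3b(y)k(y-x)/\rho$. So this region produces the second integral in the statement, with an error of at most $C\int Gf(x)\,d\Pi$.

On $\mathcal N_x$ we write
$$W_x(y)-W_x(z)=b(y)\big[\nabla k(y-x)-\nabla k(z-x)\big]+\big[b(y)-b(z)\big]\nabla k(z-x).\tag{5}$$

*Step 2: the first term of (5).* The bracket has size at most $C|y-z|\rho^{-5}$. This follows from the bound on $D^2k$ when $|y-z|\le\rho/2$, and from the bound on $\nabla k$ otherwise. Since $z\in B_{2\rho}(x)$, the contribution is at most $C\int Mf(x)\,d\Pi$.

*Step 3: the second term of (5).* We have
$$|b(y)-b(z)|\le b(y)b(z)\int|k(y-x')-k(z-x')|\,\nu(dx').$$
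The contribution is therefore at most
$$C\iint\nu(dx)\nu(dx')\iint_{\mathcal N_x}\frac{b(y)b(z)f(y)f(z)}{\langle y-x\rangle^2\langle z-x\rangle^2}\,\frac{|k(y-x')-k(z-x')|}{|y-z|}\,dy\,dz.$$
The integrand is symmetric in $y$ and $z$. At the cost of a factor $2$, we restrict to $\langle z-x'\rangle\le\rho'$, where $\rho'=\langle y-x'\rangle$. There the inequality $1-a^3\le3(1-a)$ for $0\le a\le1$ gives
$$\frac{|k(y-x')-k(z-x')|}{|y-z|}\le\frac{3k(z-x')}{\rho'}.$$
It remains to bound
$$\iint\frac{1_{\{|z-x|\le2\rho,\ \langle z-x'\rangle\le\rho'\}}}{\rho\rho'}\,\Pi(dx,dy)\,\Pi(dx',dz).$$
We distinguish three regions, using the bound on the second marginal in each.

- **$\rho'\ge\rho$.** The integrand is at most $\rho^{-2}1_{\{|z-x|\le2\rho\}}$. Integrating first in $(x',z)$ gives at most $4\int Mf(x)\,d\Pi$.

- **$\rho'<\rho$ and $f(y)>N$.** The integrand is at most $\langle y-x'\rangle^{-2}$. Integrating first in $(x,y)$ gives at most $\int I(f1_{\{f>N\}})(x')\,\Pi(dx',dz)$.

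- **$\rho'<\rho$ and $f(y)\le N$.** Here $|y-z|\le2\rho'$ and $\langle y-z\rangle\le3\rho'$. So the integrand is at most $3\rho^{-1}\langle y-z\rangle^{-1}1_{\{|y-z|\le2\rho\}}$. By (4), its integral in $(x',z)$ is at most $CMf(y)$. Integrating in $(x,y)$ gives at most $C\int_{\{f\le N\}}f\,Mf$.

Adding these bounds proves the lemma. ∎

### 2.3. Conclusion of the proof

For $\zeta\in\mathcal P^{ac}$ let $m_\zeta(a)=\sup\{\zeta(B):|B|\le a\}$. This function is continuous and vanishes at $0$.

Assume first that $\omega_0\in L^1$. Fix $T>0$ and a compact set $A$ on which $X_T$ is continuous. We claim that
$$\omega_T(X_T(A))\ge\omega_0(A).\tag{6}$$

*The test function.* Fix $N>0$ and $0<\eta<\frac14$. Let $g_t$ be the function $g$ of Lemma 5 for $f=\omega_t$, defined for a.e. $t$. Put
$$\Lambda_t(x)=C_0\int_0^tg_s(X^\delta_s(x))\,ds,$$
$$A_\delta=\{x\in A:\ \Lambda_T(x)\le\eta L,\ \ |X_T^\delta(x)-X_T(x)|\le\eta\}.$$
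Let $\varepsilon_N=\int_0^T\!\int_{\{\omega_t>N\}}\omega_t\,dx\,dt$, which tends to $0$ as $N\to\infty$. The maps $X_t^\delta$ preserve area. Lemma 4(ii) and (iii), with $w_t=1_{X_t^\delta(A)}$, give
$$\int_A\Lambda_T\le C_A\varepsilon_NL+o(L).$$
By Chebyshev's inequality and the convergence $X_T^\delta\to X_T$ in measure on $A$,
$$\limsup_{\delta\to0}|A\setminus A_\delta|\le C_A\varepsilon_N/\eta.\tag{7}$$

For $0\le t\le T$ define
$$\nu_t=(X^\delta_t)_\#\big(\delta^{1/2}e^{\Lambda_t}1_{A_\delta}\,dx\big),\qquad\Psi_t=\log(1+k*\nu_t).$$
Let $\Pi_t$ be the measure of Lemma 5 for $\omega_t$ and $\nu_t$. For a.e. $t$,
$$\int\partial_t\Psi_t\,d\omega_t=\int\Big[C_0g_t(x)-\frac{\nabla k}{k}(y-x)\cdot(K_\delta*\omega_t)(x)\Big]d\Pi_t.$$
For fixed $\delta$, the functions $g_t$ and $K_\delta*\omega_t$ are uniformly bounded. Hence $\Psi_t=\Psi_0+\int_0^t\partial_s\Psi_s\,ds$, where $\Psi_0$ and $\partial_s\Psi_s$ are smooth and uniformly bounded in $C_b^2$. By Fubini's theorem we may use $\Psi$ as a time-dependent test function in (1). Lemma 5 and Lemma 4(iii) then give
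$$\int\Psi_T\,d\omega_T-\int\Psi_0\,d\omega_0\ge-C_0\int_0^T\!\!\int\min(\omega_t,N)\,G\omega_t\,dx\,dt=-o(L).\tag{8}$$

*The initial term.* The Poisson kernel $P_\delta=\delta k/2\pi$ is an approximate identity, and $k*\nu_0=2\pi\delta^{-1/2}P_\delta*1_{A_\delta}$. By concavity, $\log(1+\lambda a)\ge a\log(1+\lambda)$ for $0\le a\le1$. So $\Psi_0\ge\frac L2\,P_\delta*1_{A_\delta}$. Since $P_\delta*\omega_0\to\omega_0$ in $L^1$, (7) yields
$$\liminf_{\delta\to0}\frac1L\int\Psi_0\,d\omega_0\ge\tfrac12\big[\omega_0(A)-m_{\omega_0}(C_A\varepsilon_N/\eta)\big].$$

*The final term.* The density of $\nu_T$ is at most $\delta^{1/2-\eta}$, so $k*\nu_T\le2\pi\delta^{-1/2-\eta}$ everywhere. Let $U_\eta$ be the closed $2\eta$-neighbourhood of $X_T(A)$. Outside $U_\eta$ we have $k*\nu_T\le\delta^{1/2-\eta}|A|\eta^{-3}$, which tends to $0$. Therefore
$$\limsup_{\delta\to0}\frac1L\int\Psi_T\,d\omega_T\le(\tfrac12+\eta)\,\omega_T(U_\eta).$$

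Insert both bounds into (8). Let $N\to\infty$ and then $\eta\to0$. Since $X_T(A)$ is compact, we obtain (6).

Now let $B$ be a Borel set. By Lusin's theorem, $X_T^{-1}(B)$ is exhausted in $\omega_0$-measure by compact sets on which $X_T$ is continuous. So (6) gives $\omega_T(B)\ge\omega_0(X_T^{-1}B)$. Both sides are probability measures in $B$, hence they are equal. Thus $\omega$ is Lagrangian.

Finally, drop the assumption $\omega_0\in L^1$. Apply the result starting from times $s\downarrow0$ at which $\omega_s\in L^1$. Then all $\omega_t$ with $t>0$ are equimeasurable densities. For open $U$,
$$\omega_0(U)\le\liminf_{t\downarrow0}\omega_t(U)\le m_{\omega_1}(|U|).$$
So $\omega_0\in L^1$, and the first case applies. ∎

## 3. Compactness, selection, and proof of Theorem 2

### 3.1. There is no defect measure

**Proposition 6.** *Let $\omega^n$ be weak solutions whose data converge in $\mathcal P$. Then a subsequence converges in $C([0,\infty);\mathcal P)$ to a weak solution.*

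*Proof.* Testing (1) with cutoffs gives $\omega_t^n(B_{2R}^c)\le\omega_0^n(B_R^c)+Ct/R^2$. For $\varphi\in C_c^\infty$, the functions $t\mapsto\int\varphi\,d\omega_t^n$ are uniformly Lipschitz. By Arzelà–Ascoli, a subsequence converges to some $\omega$.

Write
$$H_\varphi(y,z)=q(y,z):\int_0^1D^2\varphi(z+\tau(y-z))\,d\tau,$$
where $q=\frac12K(y-z)\otimes(y-z)$ off the diagonal and $q=0$ on it. The matrix $q$ is bounded, and it is continuous off the diagonal.

Fix $T$. Along a further subsequence, the measures $q\,d\omega^n_t\,d\omega^n_t\,dt$ converge weakly on $[0,T]\times\mathbb R^4$. The limit has the form $\bar q\,d\omega_t\,d\omega_t\,dt$, with $\bar q$ bounded and equal to $q$ off the diagonal. Put $Q_t(y)=\bar q(t,y,y)$. Then
$$\int\varphi\,d\omega_t-\int\varphi\,d\omega_0=\int_0^t\mathcal L_s\varphi\,ds,$$
$$\mathcal L_s\varphi=\iint_{y\ne z}H_\varphi\,d\omega_s\,d\omega_s+\sum_y\omega_s(\{y\})^2\,Q_s(y):D^2\varphi(y).$$
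The sum is the defect term of [P]. We show that it vanishes.

For symmetric $F\in C_c^\infty(\mathbb R^2\times\mathbb R^2)$,
$$\iint F\,d\omega_t\,d\omega_t-\iint F\,d\omega_0\,d\omega_0=2\int_0^t\!\!\int\mathcal L_s[F(\cdot,x)]\,d\omega_s(x)\,ds.\tag{9}$$
For finite sums of products this is the product rule. The general case follows by approximation in $C^2$.

Let $S$ be a symmetric matrix and $\psi\in C_c^\infty$. Choose an even $h\in C_c^\infty$ with $D^2h(0)=S$. Apply (9) to
$$F_\varepsilon(y,x)=\varepsilon^2h\Big(\frac{y-x}\varepsilon\Big)\psi\Big(\frac{x+y}2\Big).$$
As $\varepsilon\to0$, both $F_\varepsilon$ and $\nabla F_\varepsilon$ tend to $0$ uniformly. The Hessian $D_y^2F_\varepsilon$ stays bounded and tends pointwise to $\psi(y)S\,1_{\{x=y\}}$. In particular, $H_{F_\varepsilon(\cdot,x)}(y,z)\to0$ boundedly for $y\ne z$. Dominated convergence gives
$$\int_0^t\sum_y\omega_s(\{y\})^3\,\psi(y)\,Q_s(y):S\,ds=0.$$
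Since $t$, $\psi$ and $S$ are arbitrary, for a.e. $s$ the symmetric part of $Q_s$ vanishes at every atom of $\omega_s$. Hence (1) holds. ∎

### 3.2. Selection

The next lemma is Krylov's selection argument, in the form used in [CK, RR].

**Lemma 7.** *Let $E\subset\mathcal P$. Suppose that for each $\zeta\in E$, the set $\mathcal C_0(\zeta)$ of $E$-valued weak solutions with datum $\zeta$ is nonempty and compact. Then there is a solution flow on $E$.*

*Proof.* Enumerate as $J_1,J_2,\dots$ the continuous functionals
$$\omega\mapsto\int_0^\infty e^{-\lambda t}\int\varphi\,d\omega_t\,dt,$$
where $\lambda$ is a positive integer and $\varphi$ runs through a countable dense subset of $C_0(\mathbb R^2)$. Let $\mathcal C_j(\zeta)$ be the set of maximizers of $J_j$ on $\mathcal C_{j-1}(\zeta)$. It is nonempty and compact.

The family $\mathcal C_0$ is closed under time shifts and concatenation. Suppose $\mathcal C_{j-1}$ is too. Take $\omega\in\mathcal C_j(\zeta)$ and $\omega'\in\mathcal C_j(\omega_s)$, and let $\omega''$ be their concatenation at time $s$. Then
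$$0\ge J_j(\omega'')-J_j(\omega)=e^{-\lambda s}\big(J_j(\omega')-J_j(\omega_{s+\cdot})\big)\ge0.$$
So $\mathcal C_j$ is also closed under both operations.

By uniqueness of Laplace transforms, $\bigcap_j\mathcal C_j(\zeta)$ consists of one element $\omega^\zeta$. Closure under shifts is the flow property. ∎

### 3.3. Proof of Theorem 2

*Existence.* Let $E=\mathcal P^{ac}$ and $\zeta\in E$. By Theorem 1, every $\omega\in\mathcal C_0(\zeta)$ satisfies
$$\omega_t(U)\le m_\zeta(|U|)\qquad\text{for all }t\text{ and all open }U.$$
This bound passes to weak limits and implies absolute continuity. By Proposition 6, $\mathcal C_0(\zeta)$ is compact. Classical solutions with data $\zeta_n\to\zeta$ in $L^1$ satisfy the same bound up to an error $\|\zeta_n-\zeta\|_1$. So $\mathcal C_0(\zeta)$ is also nonempty, and Lemma 7 gives a solution flow $(\omega^\zeta)$.

Let $X^\zeta$ be the flow of $K*\omega^\zeta$, and put $\mathbb P_\zeta=X^\zeta_\#\zeta$. By Theorem 1, its marginals are $\omega^\zeta_t$, and (a) and (b) hold.

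Let $\mu=\omega_s^\zeta$. The flow property of $(\omega^\zeta)$ and the flow theorem give $\gamma_{s+t}=X_t^\mu(\gamma_s)$ almost surely under $\mathbb P_\zeta$. Also, $\mathbb P_\mu(\,\cdot\mid\gamma_0=y)$ is the Dirac mass at $X^\mu(y)$ for $\mu$-a.e. $y$. This proves (2).

*Uniqueness under (a) and (b).* Drop the superscript $\zeta$. Let $\mathbb Q$ be a law with marginals $\omega_t$ satisfying (a) and (b), and put $\xi_t=X_t(\gamma_0)$. Let $\mathbb Q_N$ be the restriction of $\mathbb Q$ to $\{\zeta(\gamma_0)\le N\}$. Under $\mathbb Q_N$, both $\gamma_t$ and $\xi_t$ have densities at most $\min(\omega_t,N)$.

Lemma 4(i) with $R=2\langle x-y\rangle$, together with (4), gives
$$|K_\delta*f(x)-K_\delta*f(y)|\le C\langle x-y\rangle\big(Gf(x)+Gf(y)\big).$$
Moreover, $\|u_t-K_\delta*\omega_t\|_1\le\|K-K_\delta\|_1\le\delta$. Differentiating $\log\langle\gamma_t-\xi_t\rangle$ and using Lemma 4(iii), we get
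$$\int\log\frac{\langle\gamma_T-\xi_T\rangle}{\delta}\,d\mathbb Q_N\le C\int_0^T\!\!\int\min(\omega_t,N)\,G\omega_t\,dx\,dt+2NT=o(L).$$
Divide by $L$ and apply Fatou's lemma. This gives $\mathbb Q_N(\gamma_T\ne\xi_T)=0$ for all $N$ and $T$. Hence $\mathbb Q=\mathbb P_\zeta$.

*Uniqueness under (a) alone for $p>3/2$.* We may assume $p<\infty$. We use an asymmetric estimate of the kind introduced in [BCD].

Let $M_0$ and $G_0$ be defined like $M$ and $G$, with suprema over all $r>0$. By the Hardy–Littlewood and Calderón–Zygmund maximal theorems, they are bounded on $L^q$ for $1<q<\infty$.

Put $f=\omega_t$ and $r=|x-y|$. Letting $\delta\to0$ in Lemma 4(i) gives, for $x,y$ outside a null set,
$$|u_t(y)-u_t(x)|\le Cr\,G_0f(x)+\int_{B_{2r}(x)}\frac{f(z)}{|y-z|}\,dz.$$
Let $a=M_0(f^{3/2})(x)$ and $c=M_0f(y)$. Split the last integral at $|y-z|=rc^{-1/2}$. The inner part is at most $Crc^{1/2}$. By Hölder's inequality, the outer part is at most
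$$C(r^2a)^{2/3}(rc^{-1/2})^{-1/3}=Cra^{2/3}c^{1/6}\le Cr(a+c^{1/2}).$$
Thus
$$|u_t(y)-u_t(x)|\le C|x-y|\Big(G_0\omega_t(x)+M_0(\omega_t^{3/2})(x)+M_0\omega_t(y)^{1/2}\Big).$$

Take $x=\xi_t$ and $y=\gamma_t$, which have absolutely continuous laws. The first two functions in parentheses are bounded in $L^p$ and $L^{2p/3}$ respectively, uniformly in $t$. Since $X$ preserves area, they are locally integrable in time along almost every trajectory of $X$. The third is locally integrable along $\mathbb Q$-almost every path, because
$$\int\omega_t\,(M_0\omega_t)^{1/2}\le C\|\zeta\|_{3/2}^{3/2}.$$
Grönwall's lemma gives $\gamma=\xi$ almost surely. ∎

## 4. Proof of Theorem 3

We compare two bounds on how much the vorticity winds around a particle. The average winding dominates the particle's kinetic action. For a particle of almost maximal displacement, planar topology limits the winding to about one turn.

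**Lemma 8.** *If $f\in C_c^\infty$ is nonnegative and $u=K*f$, then for every $x$,*
$$\int K(x-y)\cdot\big(u(x)-u(y)\big)f(y)\,dy\ge\tfrac12|u(x)|^2.$$

*Proof.* After symmetrization, the left side minus the right side equals
$$\frac12\iint\Big[K(x-y)\cdot K(x-z)+K(y-x)\cdot K(y-z)+K(z-x)\cdot K(z-y)\Big]f(y)f(z)\,dy\,dz.$$
With $a=y-x$ and $b=z-x$, the bracket multiplied by $4\pi^2$ is
$$\frac{a\cdot b}{|a|^2|b|^2}+\frac{a\cdot(a-b)}{|a|^2|a-b|^2}+\frac{b\cdot(b-a)}{|b|^2|a-b|^2}=\frac{2\big(|a|^2|b|^2-(a\cdot b)^2\big)}{|a|^2|b|^2|a-b|^2}\ge0.$$
This is Melnikov's identity for the Menger curvature [M]. ∎

Let $X$ be the flow of a classical solution, and fix $T>0$. For $x\ne y$, let $\theta(x,y)$ be the increment over $[0,T]$ of a continuous argument of $X_t(y)-X_t(x)$. The function $\theta$ is continuous. Since $u$ is bounded, $\theta(x,y)\to0$ as $|y|\to\infty$.

**Lemma 9.** *For every $x_0$ and every $\beta\in(0,\pi/2)$ there is a point $x_*$ such that*
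$$|X_T(x_*)-x_*|\ge|X_T(x_0)-x_0|\qquad\text{and}\qquad|\theta(x_*,y)|\le2\pi+\beta\quad\text{for all }y\ne x_*.$$

*Proof.* Identify $\mathbb R^2$ with $\mathbb C$, and rotate so that $X_T(x_0)-x_0$ is real and nonnegative. The displacement $X_T(x)-x$ is bounded, so the function
$$x\mapsto\operatorname{Re}(X_T(x)-x)-|x-x_0|\sin\beta$$
attains its maximum at some $x_*$. Comparison with $x_0$ gives the first assertion.

Put $\Phi(z)=X_T(x_*+z)-X_T(x_*)$. Maximality gives
$$\operatorname{Re}\Phi(z)\le\operatorname{Re}z+|z|\sin\beta.\tag{10}$$
For $r>0$ and $\alpha\in\mathbb R$, let $a(r,\alpha)=\alpha+\theta(x_*,x_*+re^{i\alpha})$. The map
$$(r,\alpha)\mapsto\big(|\Phi(re^{i\alpha})|,\,a(r,\alpha)\big)$$
lifts the homeomorphism $\Phi$ of $\mathbb C\setminus\{0\}$ to the universal cover. It is therefore a homeomorphism of $(0,\infty)\times\mathbb R$.

On the connected strip $|\alpha-\pi|<\pi/2-\beta$, inequality (10) gives $\cos a<0$. Since $a(r,\alpha)\to\alpha$ as $r\to\infty$, we have $|a-\pi|<\pi/2$ throughout this strip. In particular $|\theta|<\pi$ there.

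The set $\{a\ge3\pi/2\}$ is connected, being the preimage of a connected set under a homeomorphism. It misses the line $\alpha=\pi$. It contains points with $\alpha>\pi$, because $a(r,\alpha+2\pi)=a(r,\alpha)+2\pi$. Hence it lies in $\{\alpha>\pi\}$. In the same way, $\{a\le-3\pi/2\}$ lies in $\{\alpha<-\pi\}$.

For $|\alpha|\le\pi/2+\beta$ we thus have $|a|<3\pi/2$, and so $|\theta|=|a-\alpha|\le2\pi+\beta$. The two ranges of $\alpha$ cover all directions. ∎

*Proof of Theorem 3(a).* Take $x_*$ from Lemma 9 and put $\xi_t=X_t(x_*)$. For a nonvanishing curve $w$ we have $\frac d{dt}\arg w=2\pi K(w)\cdot\dot w$. Since $\omega_t=(X_t)_\#\omega_0$, Lemma 8 gives
$$\frac1{2\pi}\int\theta(x_*,y)\,\omega_0(y)\,dy=\int_0^T\!\!\int K(\xi_t-y)\cdot\big(u_t(\xi_t)-u_t(y)\big)\omega_t(y)\,dy\,dt\ge\frac12\int_0^T|\dot\xi_t|^2dt.$$
The left side is at most $1+\beta/2\pi$. By the Cauchy–Schwarz inequality,
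$$|X_T(x_0)-x_0|^2\le|\xi_T-\xi_0|^2\le2T(1+\beta/2\pi).$$
Let $\beta\to0$. Shifting the initial time gives (3).

*Proof of (b).* The initial laws $\zeta_n$ are tight, and all trajectories satisfy (3). So the laws $\mathbb P_n=X^n_\#\zeta_n$ are tight on $\Omega$. Let $\mathbb P$ be the limit of a subsequence. Its marginals are the limits of $\omega_t^n$, so they form a weak solution by Proposition 6. Each point of $\operatorname{supp}\mathbb P$ is a limit of points of $\operatorname{supp}\mathbb P_n$, which are fluid trajectories. Inequality (3) passes to the limit.

*Proof of (c).* For each $\zeta\in\mathcal P$, the set of weak solutions with datum $\zeta$ is nonempty by (b) and compact by Proposition 6. Apply Lemma 7 with $E=\mathcal P$. ∎

## References

[BBC] A. Bohun, F. Bouchut, G. Crippa, *Lagrangian solutions to the 2D Euler system with $L^1$ vorticity and infinite energy*, Nonlinear Anal. 132 (2016).

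[BC] F. Bouchut, G. Crippa, *Lagrangian flows for vector fields with gradient given by a singular integral*, J. Hyperbolic Differ. Equ. 10 (2013).

[BCD] E. Brué, M. Colombo, C. De Lellis, *Positive solutions of transport equations and classical nonuniqueness of characteristic curves*, Arch. Ration. Mech. Anal. 240 (2021).

[BCK] E. Brué, M. Colombo, A. Kumar, *Flexibility of two-dimensional Euler flows with integrable vorticity*, arXiv:2408.07934.

[BJ] D. Bresch, P.-E. Jabin, *Global existence of weak solutions for compressible Navier–Stokes equations: thermodynamically unstable pressure and anisotropic viscous stress tensor*, Ann. of Math. 188 (2018).

[CD] G. Crippa, C. De Lellis, *Estimates and regularity results for the DiPerna–Lions flow*, J. Reine Angew. Math. 616 (2008).

[CFW] D. Cao, J. Fan, G. Wang, *An improved bound on the support diameter of nonnegative planar Euler vorticity*, arXiv:2609.16869.

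[CK] J. Cardona, L. Kapitanski, *Semiflow selection and Markov selection theorems*, Topol. Methods Nonlinear Anal. 56 (2020).

[CNSS] G. Crippa, C. Nobili, C. Seis, S. Spirito, *Eulerian and Lagrangian solutions to the continuity and Euler equations with $L^1$ vorticity*, SIAM J. Math. Anal. 49 (2017).

[Co] M. P. Coiculescu, *Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$*, Parts I and II, arXiv:2610.30655 and arXiv:2611.10211.

[CS] G. Crippa, S. Spirito, *Renormalized solutions of the 2D Euler equations*, Comm. Math. Phys. 339 (2015).

[D] J.-M. Delort, *Existence de nappes de tourbillon en dimension deux*, J. Amer. Math. Soc. 4 (1991).

[DG] M. Donati, L. Godard-Cadillac, *Hölder regularity for collapses of point vortices*, arXiv:2111.14230.

[DL] R. DiPerna, P.-L. Lions, *Ordinary differential equations, transport theory and Sobolev spaces*, Invent. Math. 98 (1989).

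[LMN] M. Lopes Filho, A. Mazzucato, H. Nussenzveig Lopes, *Weak solutions, renormalized solutions and enstrophy defects in 2D turbulence*, Arch. Ration. Mech. Anal. 179 (2006).

[M] M. Melnikov, *Analytic capacity: discrete approach and curvature of measure*, Sb. Math. 186 (1995).

[P] F. Poupaud, *Diagonal defect measures, adhesion dynamics and Euler equation*, Methods Appl. Anal. 9 (2002).

[RR] M. Rehmeier, M. Romito, *2D vorticity Euler equations: Superposition solutions and nonlinear Markov processes*, arXiv:2407.16609.

[RRö] M. Rehmeier, M. Röckner, *On nonlinear Markov processes in the sense of McKean*, arXiv:2212.12424.

[S] S. Schochet, *The weak vorticity formulation of the 2-D Euler equations and concentration-cancellation*, Comm. Partial Differential Equations 20 (1995).
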